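\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\def\SL{{\rm SL}}
\def\PSL{{\rm PSL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\capa}{cap}
\def\E{{\mathbf E}}
\def\one{{\mathbf 1}}
\def\OO{{\mathcal O}}
\def\TT{{\mathcal T}}
\def\En{{\mathcal E}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\m{{\mathfrak m}}
\def\cu{{\mathfrak c}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}

\begin{document}

\title{The length spectra of arithmetic fiber groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

For a discrete subgroup $\Lambda$ of $\SL_2(\C)$, write ${\mathfrak L}(\Lambda)$ for the set of lengths of closed geodesics in $\HH^3/\Lambda$, each length being listed once. Canary and Leininger \cite{CL} showed that, for a finitely generated, torsion-free, geometrically infinite Kleinian group, this set is discrete exactly when the group is a fiber subgroup or a singular fiber subgroup of a lattice. One would like to know which discrete set it is. Lengths are determined by traces, so when the lattice is arithmetic this is a Diophantine problem.

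We solve this problem, up to a set of density zero, whenever the lattice is derived from a quaternion algebra. More generally, we solve it for all abelian covers of such orbifolds in dimensions two and three. Only a vanishing proportion of the closed geodesics lift to an infinite abelian cover. Nevertheless, almost every trace allowed by congruences survives. The proof also gives a local limit theorem for the homology classes of the closed geodesics with a given trace, which we record at the end.

Let $K$ be a number field and let $B$ be a quaternion algebra over $K$ which is ramified at all archimedean places but one. Embed $K$ in $\C$ by the remaining place, and let $d=1$ or $2$ according as this place is real or complex. If $\OO$ is a maximal order of $B$, its group $\Gamma_0=\OO^1$ of elements of norm one is a lattice in $G=\SL_2(\R)$ or $\SL_2(\C)$, and acts on $\HH^{d+1}$. Let $\TT(X)$ be the set of integers $t$ of $K$ such that $|t|\le X$, $t\notin[-2,2]$, and $t$ lies in $(-2,2)$ at every other archimedean place. It contains the traces of modulus at most $X$ of all loxodromic elements of $\Gamma_0$.

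We say that $t$ is {\em admissible} for $\Lambda\subset\Gamma_0$ if, modulo every nonzero ideal, it is congruent to the trace of an element of $\Lambda$. We write $\overline\Lambda$ for the intersection of the congruence subgroups of $\Gamma_0$ which contain $\Lambda$.

\begin{theorem}\label{main}
Let $\Gamma$ be a subgroup of finite index in $\Gamma_0$, and let $\Lambda$ be a group with $[\Gamma,\Gamma]\subset\Lambda\subset\Gamma$. Then $\overline\Lambda$ is a lattice, and the number of $t\in\TT(X)$ which are admissible for $\Lambda$ is asymptotic to $cX^d$ for some $c>0$. All but $o(X^d)$ of these are traces of elements of $\Lambda$.
\end{theorem}

The lattice $\Gamma$ need not be cocompact, torsion-free or congruence. For Kleinian groups we obtain the following consequences.

\begin{cor}\label{fibers}
Suppose that $d=2$ and that $\Lambda\subset\Gamma_0$ is the preimage of a finitely generated, torsion-free, geometrically infinite subgroup of $\PSL_2(\C)$. Then the conclusions of Theorem \ref{main} hold for $\Lambda$, and as $\ell\to\infty$
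$$\#\bigl({\mathfrak L}(\Lambda)\cap[0,\ell]\bigr)\sim\#\bigl({\mathfrak L}(\overline\Lambda)\cap[0,\ell]\bigr)\asymp e^{\ell}.$$
\end{cor}

\begin{cor}\label{many}
There are infinitely many pairwise incommensurable, doubly degenerate, closed surface groups whose length sets are subsets of density one in the length set of a single closed hyperbolic 3-manifold.
\end{cor}

Theorem \ref{main} proves the Asymptotic Length-Saturation Conjecture of Kontorovich and Zhang \cite{KZ} for these groups, with the necessary conditions at the other archimedean places built into $\TT(X)$. They proved their conjecture for Zariski dense subgroups of $\SL_2(\Z)$ which contain a parabolic, and remarked that without a parabolic even a positive proportion of traces was out of reach (see also \cite{BK}). Ogrodnik \cite{Og} studied the local-global conjecture for the commutator subgroup of $\Gamma(2)$, which has no parabolics. Theorem \ref{main} gives the density one form of that conjecture. It applies equally to the punctured torus fiber of the figure eight knot complement. Counts of distinct lengths for arithmetic 3-manifolds go back to Marklof \cite{Ma}. We do not settle the conjecture of \cite{KZ} for general thin groups, and we give no rate for the exceptional set. That set can be infinite even for lattices \cite{KZ}.

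Our method is to move a closed geodesic by Hecke correspondences. This preserves its trace, and we show that it nearly randomizes its homology class. The use of the ideal class group in this way is in the spirit of Linnik's ergodic method \cite{EMV}, and the average over pairs of primes resembles K\'atai's criterion \cite{Ka}. Homology classes are detected by characters, as in \cite{PS,KS,Ep}. The main point is a lower bound for twisted eigenvalues which is uniform over the correspondences (Proposition \ref{uniform}).

\medskip\noindent
{\bf Proof of Theorem \ref{main}:}
The facts we use about quaternion algebras, including strong approximation, can be found in \cite{MR} and \cite{V}. The letters $c$ and $C$ denote positive constants which may depend on the fixed groups and may change from line to line. Quotients of $\HH^{d+1}$ are orbifolds, and integrals over them are divided by the volume. The norm of an ideal $\p$ is $|\p|$.

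The group $\Gamma_0$ is dense in $\widehat\OO^1=\prod_\p\OO_\p^1$. The closure of $\Gamma$ is open, and so is the closure of its commutator subgroup. Hence $\overline\Lambda$ is a congruence subgroup, with the same admissible integers as $\Lambda$. After shrinking $\Gamma$, we may assume that $\Lambda$ is the kernel of a surjection $\phi:\Gamma\to\Z^r$. Put $M=\HH^{d+1}/\Gamma$ and $n=[\Gamma_0:\Gamma]$, and let $\chi_\theta=e^{i\theta\cdot\phi}$ for $\theta\in\R^r$.

We begin by choosing a way to count closed geodesics. Fix a smooth radial probability density $\kappa$ on $G$ which has small support and is positive at the identity. Let $k_R=\kappa*\sigma_R*\kappa$, where $\sigma_R$ is the radial probability measure on the elements that move the basepoint a distance $R$. As a function of that distance, $k_R$ is supported in $[R-1,R+1]$, is at most $Ce^{-dR}$, and is at least $ce^{-dR}$ on $[R-c,R+c]$.

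On eigenfunctions of the Laplacian with eigenvalue $\lambda$, the kernel $k_R$ acts by $h_R(\lambda)=\widehat\kappa(\lambda)^2\Phi_\lambda(R)$, where $\Phi_\lambda$ is the spherical function. We have $|\Phi_\lambda(R)|\le Ce^{-cR}$ for $\lambda\ge 1/8$. Uniformly on $[0,1/8]$,
$$h_R(0)=1,\qquad 0\le h_R(\lambda)\le Ce^{-R\lambda/d},\qquad h_R(\lambda)=e^{-R\lambda/d}+o(1)$$
as $R\to\infty$. For a class function $f$ on a lattice $\Gamma'$, set
$$\E_{\Gamma'}(f)=\int_{\Gamma'\backslash G}\ \sum_{\gamma\in\Gamma'\ {\rm loxodromic}}f(\gamma)\,k_R(x^{-1}\gamma x)\,dx,$$
where $dx$ is the Haar measure for which $k_R$ has integral one. Write $\E=\E_{\Gamma_0}$. If $\Ind$ denotes induction from $\Gamma'\subset\Gamma_0$ to $\Gamma_0$, then $\E(\Ind f)=\E_{\Gamma'}(f)$. We measure class functions on $\Gamma_0$ by the seminorm
$$\|f\|_R=\sum_t\bigl|\E(f\,\one_{\tr=t})\bigr| .$$

\begin{lemma}\label{count}
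Let $\rho$ be a finite dimensional unitary representation of a finite index subgroup $\Gamma'$ of $\Gamma_0$, and let $D=[\Gamma_0:\Gamma']\dim\rho$. The spectrum in $[0,1/8]$ of the Laplacian twisted by $\rho$ consists of $O(D)$ eigenvalues $\lambda_j$, and
$$\E_{\Gamma'}(\tr\rho)=\sum_jh_R(\lambda_j)+O(De^{-cR}).$$
\end{lemma}

This is a crude form of the trace formula. To prove it, induce so that $\Gamma'=\Gamma_0$. Integrate $\sum_\gamma\tr\rho(\gamma)\,k_R(x^{-1}\gamma x)$ over the points of height at most $e^R$ in the cusps, together with the compact part. Loxodromic elements contribute nothing elsewhere.

Sections supported in the cusps have Rayleigh quotient at least $d^2/4$. So the spectrum in $[0,1/8]$ is discrete, and by Agmon's estimate each of its unit eigenfunctions has mass $O(Y^{-c})$ above height $Y$, uniformly in $\rho$. On the diagonal at height $y$, the kernel of $\kappa*\kappa$ has trace $O(Dy^d)$. This bounds the number of $\lambda_j$ by $O(D)$, and the contribution of the remaining spectrum by $O(DRe^{-cR})$.

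The parabolic elements contribute at most
$$CDe^{-dR}\int_{ce^{-R/2}}^{e^R}(ye^{R/2})^d\,y^{-d-1}\,dy=O(DRe^{-dR/2}).$$
The finitely many elliptic classes obey the same bound, since only points within $R/2+O(1)$ of the fixed set contribute. This proves Lemma \ref{count}.

\medskip
The congruence subgroups of $\Gamma_0$ have a uniform spectral gap \cite{JL,GJ}. We need the following consequence for subgroups which are not congruence.

\begin{lemma}\label{few}
For each $k$ there is $c_k>0$ with the following property. If $\Gamma'$ has index at most $k$ in a congruence subgroup of $\Gamma_0$, then the Laplacian twisted by a unitary character of $\Gamma'$ has at most $k$ eigenvalues, and no other spectrum, below $c_k$.
\end{lemma}

Indeed, regard the sections as sections of a flat Hermitian bundle of rank at most $k$ over the congruence orbifold. If a unit section $u$ has energy at most $\epsilon$, then so does the function $|u|$, and the spectral gap gives $\int\bigl||u|^2-1\bigr|\le C\sqrt\epsilon$. Suppose that this holds on a space with orthonormal basis $u_0,\dots,u_k$. By polarization, the pointwise Gram matrix of the $u_j$ is within $O_k(\sqrt\epsilon)$ of the identity in $L^1$. This matrix is singular at every point, so $\epsilon$ is bounded below. This proves Lemma \ref{few}.

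\medskip
We now introduce the Hecke correspondences. Let ${\mathcal S}$ be the set of primes $\p$ of $K$ which are unramified in $B$ and have a totally positive generator. Fix such a generator, and let $D_\p$ be the set of elements of $\OO$ having it as their reduced norm. By strong approximation, $D_\p/\Gamma_0$ is identified with the set of neighbors of $\OO_\p$ in the Bruhat--Tits tree. The group $\Gamma_0$ acts doubly transitively on this set, and transitively on $D_\p/\Gamma_0\times D_\q/\Gamma_0$ when $\p\ne\q$. For a class function $f$ on $\Gamma_0$, put
$$T_\p f(\gamma)=\sum_{a\in D_\p/\Gamma_0,\ \ a^{-1}\gamma a\in\Gamma_0}f(a^{-1}\gamma a).$$
For any $a\in D_\p$, the number $\E(f'\,T_\p f)$ is the value of $\E_{\Gamma_0\cap a\Gamma_0a^{-1}}$ on $f'(\gamma)f(a^{-1}\gamma a)$. Conjugating by $a$, and noting that a scalar multiple of $a^{-1}$ lies in $D_\p$, we find that $\E(f'\,T_\p f)=\E(f\,T_\p f')$.

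\begin{lemma}\label{key}
Let $f$ be a class function on $\Gamma_0$ with $|f|=O(1)$, and let ${\mathcal P}\subset{\mathcal S}$ consist of $P\ge2$ primes of norm $R^{O(1)}$. Then, for large $R$,
$$\|f\|_R^2\le C\Bigl(\frac1P+\max_{\p\ne\q\in{\mathcal P}}\bigl({\rm Re}\,\E(T_\p f\;\overline{T_\q f})\bigr)_+\Bigr).$$
\end{lemma}

To see this, let $T$ be the average of the $T_\p$ over ${\mathcal P}$. Choose a function $\psi$ of the trace with $|\psi|\le1$ and $\E(f\psi)=\|f\|_R$. Conjugation preserves traces, so $T\psi=\psi\,T1$, and hence
$$\|f\|_R=\E(\psi\,Tf)+\E\bigl(f\psi\,(1-T1)\bigr).$$
By Lemma \ref{count} and the spectral gap, up to errors $O(e^{-cR})$ we have $\E(1)=\E(T_\p1)=\E(T_\p1\,T_\q1)=1$ for $\p\ne\q$, and $\E((T_\p1)^2)=2$. Thus $\E((1-T1)^2)\le C/P$, and the diagonal terms in $\E(|Tf|^2)$ contribute at most $C/P$. Lemma \ref{key} follows from the Cauchy--Schwarz inequality.

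\medskip
If $f=\Ind g$ for a class function $g$ on $\Gamma$, then
\begin{equation}\label{mackey}
\E(T_\p f\;\overline{T_\q f})=\sum_{(a,b)}\E_{\Gamma_{a,b}}(g_1\overline{g_2}),\qquad \Gamma_{a,b}=a\Gamma a^{-1}\cap b\Gamma b^{-1}.
\end{equation}
Here $g_1(\gamma)=g(a^{-1}\gamma a)$ and $g_2(\gamma)=g(b^{-1}\gamma b)$, and $(a,b)$ runs over the at most $n^2$ orbits of $\Gamma_0$ on $D_\p/\Gamma\times D_\q/\Gamma$. The group $\Gamma_{a,b}$ has index at most $n^2$ in $a\Gamma_0a^{-1}\cap b\Gamma_0b^{-1}$, which is a congruence subgroup of index $(|\p|+1)(|\q|+1)$ in $\Gamma_0$.

We call $N=\HH^{d+1}/\Gamma_{a,b}$ a {\em Hecke cover} of level $|\p\q|$. It has two covering maps $p_1,p_2:N\to M$ of the same degree. As the level tends to infinity, the corresponding image of $\Gamma_{a,b}\backslash G$ in $\Gamma\backslash G\times\Gamma\backslash G$ becomes equidistributed. This follows from Ratner's theorem and does not require $\Gamma$ to be congruence; see Eskin and Oh \cite{EO}.

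Choose disjoint cusp neighborhoods $\{(x,y):y\ge1\}$ in $M$, if there are any cusps, and set $y=1$ elsewhere. The classes in $H^1(M;\R)$ which vanish on the cusps are represented by harmonic forms that decay rapidly in the cusps. We may therefore represent $\theta\cdot\phi$, linearly in $\theta$, by a closed form $\omega_\theta=\alpha_\theta+\beta_\theta$. Here $\alpha_\theta$ is such a harmonic form, $\beta_\theta=\xi_\cu\cdot dx$ in each cusp $\cu$ for a constant vector $\xi_\cu\in\R^d$, and $\beta_\theta$ depends only on these vectors. If $\tau=\tau(\theta)=\max|\xi_\cu|$, then $|\alpha_\theta|\le C|\theta|$ and $|\beta_\theta|\le C\tau y$. When $M$ is compact, $\tau=0$.

Let $a_\cu$ be the Euclidean measure of the cross-section of $\cu$, divided by $\vol(M)$. Define
\begin{equation}\label{Q}
Q(\theta)=\int_M|\alpha_\theta|^2+\sum_\cu\capa(\cu),\qquad
\capa(\cu)=\begin{cases}a_\cu|\xi_\cu|&(d=1),\\ a_\cu|\xi_\cu|^2\log(2+1/\tau)&(d=2).\end{cases}
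\end{equation}
For bounded $\theta$, this is comparable to $|\theta|^2+\tau$ if $d=1$, and to $|\theta|^2+\tau^2\log(2+1/\tau)$ if $d=2$. It increases along rays, and $Q(2\theta)\ge2Q(\theta)$.

For a closed form $\Omega$ on $N$, let $\lambda(\Omega)$ be the infimum of the energy $\int_N|du-i\Omega u|^2$ over functions with $\int_N|u|^2=1$. This is the bottom of the spectrum twisted by the character $\exp(i\int\Omega)$. Put $\Omega_\theta=p_1^*\omega_\theta-p_2^*\omega_\theta$. The proofs of the next four propositions are postponed.

\begin{prop}\label{uniform}
There are $c>0$ and an integer $m\ge1$ such that, for every Hecke cover of sufficiently large level and every $\theta\in\R^r$,
$$\lambda(\Omega_\theta)\ge c\min\bigl\{Q(\theta-\theta_0):\theta_0\in\tfrac{2\pi}m\Z^r\bigr\}.$$
\end{prop}

\begin{prop}\label{small}
Let $\epsilon>0$. On any fixed Hecke cover whose level is large enough in terms of $\epsilon$, we have $\lambda(p_i^*\omega_\theta)=(1+o(1))Q(\theta)$ as $\theta\to0$, and $\lambda(\Omega_\theta)\ge(2-\epsilon)Q(\theta)$ for all sufficiently small $\theta$.
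\end{prop}

\begin{prop}\label{noncong}
If $\rho$ is an irreducible representation of $\Gamma_0$ with finite image whose kernel is not a congruence subgroup, then $\|\tr\rho\|_R\to0$ as $R\to\infty$.
\end{prop}

\begin{prop}\label{class}
Let $\Gamma_1$ be a congruence subgroup of $\Gamma_0$, and let $X=e^{R/2-1}$. The number of $t\in\TT(X)$ admissible for $\Gamma_1$ is asymptotic to $cX^d$, with $c>0$. For every $\epsilon>0$ there is $\delta>0$ such that, for large $R$, all but $\epsilon X^d$ of them satisfy $\E_{\Gamma_1}(\one_{\tr=t})\ge\delta X^{-d}$.
\end{prop}

We may replace $m$ by a multiple, so we assume that $\Gamma_m=\phi^{-1}(m\Z^r)$ lies in $\overline\Lambda$. Suppose for now that $r\ge1$. Apply Lemma \ref{key} to $\Ind\chi_\theta$, using $\lceil R^{4r}\rceil$ primes with norms between a large constant and $R^{5r}$. Each term of (\ref{mackey}) is evaluated by Lemma \ref{count}. By Lemma \ref{few}, all but $n^2$ of its eigenvalues are bounded away from zero, and together these contribute $O(e^{-cR})$. Proposition \ref{uniform} controls the others. Thus
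\begin{equation}\label{minor}
\|\Ind\chi_\theta\|_R\le C\exp\bigl(-cR\min_{\theta_0}Q(\theta-\theta_0)\bigr)+CR^{-2r}.
\end{equation}

Next fix $A>0$ and $\theta_0\in\frac{2\pi}m\Z^r$. We claim that, uniformly for $RQ(\theta)\le A$,
\begin{equation}\label{major}
\bigl\|\Ind\chi_{\theta_0+\theta}-e^{-RQ(\theta)/d}\Ind\chi_{\theta_0}\bigr\|_R\to0\qquad(R\to\infty).
\end{equation}
Put $z=e^{-RQ(\theta)/d}$ and $g=\chi_{\theta_0}(\chi_\theta-z)$. This time use a fixed set of more than $1/\epsilon$ primes, so large that Proposition \ref{small} applies. On each of the finitely many Hecke covers involved, $g_1\overline{g_2}$ is a combination of four characters. As $R\to\infty$, all four converge to the character $\chi=\exp(i\int\Omega_{\theta_0})$.

Unit sections with energy tending to zero have $|u|\to1$ in $L^2$, so they subconverge in $L^2$ to a parallel section for $\chi$. Hence, for each of the four characters, at most one eigenvalue can tend to zero, and none does unless $\chi$ is trivial. If $\chi$ is nontrivial, Lemma \ref{count} gives $\E_{\Gamma_{a,b}}(g_1\overline{g_2})\to0$. If $\chi$ is trivial, Lemma \ref{count} and Proposition \ref{small} give
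$${\rm Re}\,\E_{\Gamma_{a,b}}(g_1\overline{g_2})\le z^{2-\epsilon}-2z^2+z^2+o(1)\le e^{\epsilon A}-1+o(1).$$
Since $\epsilon$ is arbitrary, Lemma \ref{key} proves (\ref{major}).

For $v\in\Z^r$ set
$$w_R(v)=(2\pi)^{-r}\int_{\R^r}e^{-RQ(\theta)/d-i\theta\cdot v}\,d\theta .$$
The inequality $Q(2\theta)\ge2Q(\theta)$ gives $\vol\{Q\le2s\}\le2^r\vol\{Q\le s\}$. It follows that $w_R(0)\asymp\vol\{Q\le1/R\}\ge cR^{-r}$. It also follows that $w_R(0)^{-1}\int_{RQ>A}e^{-cRQ}$ tends to zero as $A\to\infty$, uniformly in $R$.

Now write $\one_{\phi=v}$ as the average of $\chi_\theta e^{-i\theta\cdot v}$ over $\R^r/2\pi\Z^r$. Use (\ref{major}) on the $m^r$ sets where $RQ(\theta-\theta_0)\le A$, and (\ref{minor}) elsewhere. Letting $R$ and then $A$ tend to infinity, we obtain, uniformly in $v$,
\begin{equation}\label{llt}
\bigl\|\Ind\one_{\phi=v}-w_R(v)\,m^r\Ind\one_{\phi\equiv v\ ({\rm mod}\ m)}\bigr\|_R=o(w_R(0)).
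\end{equation}
When $r=0$ this holds trivially, with $w_R=1$.

Take $v=0$. The function $m^r\Ind\one_{\phi\equiv0}$ is the permutation character of $\Gamma_0/\Gamma_m$. The groups $\Gamma_m$ and $\overline\Lambda$ have the same image in every congruence quotient. So this character differs from that of $\Gamma_0/\overline\Lambda$ by a fixed sum of characters to which Proposition \ref{noncong} applies. If $t$ is not the trace of an element of $\Lambda$, then $\Ind\one_{\phi=0}$ vanishes on the elements of trace $t$. Therefore (\ref{llt}) implies
$$\sum_{t\notin\tr\Lambda}\E_{\overline\Lambda}(\one_{\tr=t})\to0 .$$
By Proposition \ref{class}, at most $\epsilon X^d+o(X^d)$ admissible elements of $\TT(X)$ are missing from $\tr\Lambda$. This proves Theorem \ref{main}, given the four propositions.

\bigskip\noindent
{\bf Proof of Proposition \ref{uniform}:}
For a function $u$ and an integer $j\ge0$, put $u_j=|u|e^{ij\arg u}$. Then
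\begin{equation}\label{power}
|du_j-ij\Omega u_j|\le\max(1,j)\,|du-i\Omega u|,
\end{equation}
so $\lambda(j\Omega)\le j^2\lambda(\Omega)$ for $j\ge1$.

It is enough to find $c>0$ such that $\lambda(\Omega_\theta)\ge cQ(\theta)$ whenever $|\theta|\le c$ and the level is at least $1/c$. Indeed, by Dirichlet's theorem there is a $J$ such that every $\theta$ can be written as $\theta_0+\theta'$, with $j\theta_0\in2\pi\Z^r$ and $|j\theta'|\le c$ for some $1\le j\le J$. Then
$$J^2\lambda(\Omega_\theta)\ge\lambda(\Omega_{j\theta})=\lambda(\Omega_{j\theta'})\ge cQ(\theta'),$$
and we may take $m=J!$.

We first observe that the two maps from a Hecke cover rarely go far into a cusp together. Let $y_i=y\circ p_i$. The preimage under $p_1$ of the cusp neighborhoods is a union of vertical rays, which we weight by the Euclidean measure of their initial points.

\begin{lemma}\label{rays}
For every $\delta>0$ there is $Y_\delta$ such that, on every Hecke cover of large enough level, $y_2\le Y_\delta+\delta y_1$ along all but a proportion $\delta$ of these rays.
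\end{lemma}

Fix a large $Y$. By equidistribution, the proportion of the layer $Y\le y_1\le2Y$ on which $y_2>\sqrt Y$ is $O(Y^{-1/2})$ once the level is large. The function $\log y_2$ is 1-Lipschitz. So a ray which meets this layer at a point with $y_2\le\sqrt Y$ satisfies $y_2\le2Y^{3/2}+y_1/\sqrt Y$ throughout. This proves Lemma \ref{rays}.

\medskip
Suppose that the required $c$ does not exist. Then there is a sequence of Hecke covers $N$ with level tending to infinity, of vectors $\theta\to0$, and of unit functions $u$, such that
$$\En=\int_N|du-i\Omega u|^2=o(Q(\theta)),\qquad\Omega=\Omega_\theta .$$
We pass to subsequences freely. We will show that the argument of $u$ concentrates on finitely many values, and that the twisting makes this impossible.

Each $N$ covers a congruence orbifold with degree at most $n^2$. The root mean square of $|u|$ over the fibers has energy at most $\En$, so it is within $C\sqrt\En$ in $L^2$ of a constant which is at most one. Hence
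\begin{equation}\label{spread}
\int_NH|u|^2\le C\Bigl(\int_NH+\En\Bigr)\qquad\text{whenever }0\le H\le1 .
\end{equation}
In the same way, the spectral gap of $M$ shows that the mean of $|u|^2$ over the fibers of $p_1$ tends to $1$ in $L^1(M)$.

From now on let $H=\min(1,\tau y_1+\tau y_2)$ and $\zeta=(1-\tau y_1)_+(1-\tau y_2)_+$. Then
$$|1-\zeta|+|d\zeta|+\zeta|p_1^*\beta_\theta|+\zeta|p_2^*\beta_\theta|\le CH .$$
By (\ref{power}) and (\ref{spread}), for $0\le j\le n^2$ the function $\zeta u_j$ has untwisted energy $o(1)$, and differs from $u_j$ by $o(1)$ in $L^2$. Lemma \ref{few} now forces the limiting Gram matrix of $u_0,\dots,u_{n^2}$ to be singular. So there is a nonzero polynomial $\Pi$ with $\int|u|^2|\Pi(e^{i\arg u})|^2\to0$. Let $Z$ be the finite set of angles $b$ with $\Pi(e^{ib})=0$. Then, with respect to the probability measure $|u|^2\,d\!\vol$, the argument of $u$ concentrates on $Z$. There are two cases.

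\smallskip
{\em Suppose that $Q(\theta)=O(|\theta|^2)$.} This is the only case when $M$ is compact. We have $\tau=o(|\theta|)$, and even $\tau=O(|\theta|^2)$ if $d=1$. The integral of $H$ is $O(\tau)$ if $d=2$ and $O(\tau\log(2+1/\tau))$ if $d=1$. So (\ref{spread}) gives $\int H|u|^2=o(|\theta|)$.

The forms $\alpha_\theta/|\theta|$ converge to a nonzero harmonic form $\alpha$. The form $\eta=p_1^*\alpha-p_2^*\alpha$ is coclosed and uniformly bounded. Choose a smooth function $g$ on the circle with $g'=1$ on $Z$. Since
$$d\bigl(|u|^2g(\arg u)\bigr)=|u|^2g'(\arg u)\,\Omega+O\bigl(|u|\,|du-i\Omega u|\bigr)$$
and $\sqrt\En=o(|\theta|)$, we obtain
$$0=\int_N\bigl\langle d\bigl(\zeta|u|^2g(\arg u)\bigr),\eta\bigr\rangle=|\theta|\int_N|u|^2g'(\arg u)|\eta|^2+o(|\theta|).$$
Hence $\int|u|^2|\eta|^2\to0$.

Regard $\alpha$ as a vector-valued function on $\Gamma\backslash G$, by taking components in a frame. It is nonzero almost everywhere and rotates with the frame, so $\alpha(x)\ne\alpha(x')$ for almost every pair $(x,x')$. By equidistribution, the set $\{|\eta|<\delta\}$ eventually has volume as small as we like, if $\delta$ is small enough. By (\ref{spread}) it then carries less than half of the mass of $|u|^2$. This is a contradiction.

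\smallskip
{\em Suppose that $|\theta|^2=o(Q(\theta))$.} Then $|\theta|=O(\sqrt\tau)$. Also $\En=o(\tau)$ if $d=1$, and $\En=o(\tau^2\log(1/\tau))$ if $d=2$. Fix a cusp $\cu$ of $M$ with $|\xi_\cu|=\tau$. Since $\xi_\cu\ne0$, its stabilizer acts by translations. Horizontal translation $z\mapsto z+s$ is therefore well defined and volume preserving on $p_1^{-1}(\cu)$. Choose an angle $b$ with $(Z+b)\cap Z=\emptyset$, and $s\in\R^d$ with $\xi_\cu\cdot s=b$ and $|s|\le C/\tau$. Let $W$ be the part of $p_1^{-1}(\cu)$ where $1\le y_1\le2$. By the remark following (\ref{spread}), $\int_W|u|^2\ge c$.

Join $z\in W$ to $z+s$ by rising to a height in $[Y,2Y]$, moving horizontally, and descending. Apply Cauchy--Schwarz along these paths and average over the height. If $\En_Y$ is the part of the energy in the layer $Y\le y_1\le2Y$, we get
$$\int_W\Bigl|u(z+s)-\exp\Bigl(i\int_z^{z+s}\Omega\Bigr)u(z)\Bigr|^2\le C\bigl(Y^d\En+\tau^{-2}Y^{d-2}\En_Y\bigr).$$
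If $d=1$, take $Y=1/\tau$. If $d=2$, take a power of two in $[2,\tau^{-1/2}]$ with $\En_Y\le C\En/\log(1/\tau)$. In both cases the right side tends to zero.

As $\Omega$ is closed, we may compute its integral along the path which rises to height $1/\tau$. This path has length $O(\log(1/\tau))$, and its horizontal part has bounded length. If the rays through $z$ and $z+s$ both satisfy the inequality of Lemma \ref{rays}, then
$$\Bigl|\int_z^{z+s}\Omega-b\Bigr|\le C\bigl((|\theta|+\tau Y_\delta)\log(1/\tau)+\delta\bigr)=C\delta+o(1).$$
So the integral tends to $b$ in measure on $W$. Using (\ref{spread}), we conclude that $\int_W|u(z+s)-e^{ib}u(z)|^2\to0$. But the arguments of $u(z+s)$ and of $e^{ib}u(z)$ concentrate on the disjoint sets $Z$ and $Z+b$. Thus $\int_W|u|^2\to0$. This contradiction proves Proposition \ref{uniform}.

\bigskip\noindent
{\bf Proof of Proposition \ref{small}:}
Fix $N$. Let $\Omega$ be one of $p_1^*\omega_\theta$, $p_2^*\omega_\theta$ and $\Omega_\theta$, and decompose it accordingly as $\alpha+\beta$. Far out in each cusp $\cu$ of $N$ we have $\beta=\xi_\cu\cdot dx$ with $|\xi_\cu|=O(\tau)$. Define $Q_N(\Omega)$ by the formula (\ref{Q}) on $N$, keeping the same $\tau$. Then $Q_N(p_i^*\omega_\theta)=Q(\theta)$. We claim that
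\begin{equation}\label{asymp}
\lambda(\Omega)=Q_N(\Omega)+o(Q(\theta))\qquad(\theta\to0).
\end{equation}
Such expansions go back to \cite{PS,Ep}, and we include the short argument. Note that $\tau^2+\tau|\theta|=o(Q(\theta))$.

Fix a large $Y$. Consider the functions of $y$ on the part $y\ge Y$ of $\cu$ which equal $1$ at $y=Y$. Among them, the energy for $\beta$ is minimized by a multiple of the Bessel function $y^{d/2}K_{d/2}(|\xi_\cu|y)$, or by the constant if $\xi_\cu=0$. The minimum is $a_\cu|\xi_\cu|$ if $d=1$, and $a_\cu|\xi_\cu|^2(\log(1/|\xi_\cu|)+O(1))$ if $d=2$. In both cases it equals $\capa(\cu)+O(\tau^2)$. Using these minimizers in the cusps and the constant $1$ elsewhere gives the upper bound in (\ref{asymp}).

For the lower bound, let $u$ be a unit ground state. After a change of phase, $u\to1$ in $H^1_{\rm loc}$. In the cusps $*\alpha$ has a rapidly decaying primitive. Cutting it off gives a coclosed form $\alpha'$, linear in $\theta$, with $\int|\alpha-\alpha'|^2\le\delta|\theta|^2$ and with support below a height $Y=Y(\delta)$. The energy below that height is at least
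$$2\,{\rm Re}\int u\langle\Omega,\alpha'\rangle-\int|\alpha'|^2\ \ge\ \int|\alpha|^2-\delta|\theta|^2+o(Q(\theta)).$$
Above that height, remove $\alpha$ by a gauge transformation of size $O(|\theta|)$, and keep only the constant Fourier mode of $u$. The energy in $\cu$ is then seen to be at least $(1-o(1))\capa(\cu)-O(\tau^2)$. This proves (\ref{asymp}).

It remains to show that $Q_N(\Omega_\theta)\ge(2-\epsilon/2)Q(\theta)$ when the level is large. The frame components of a form have mean zero on $\Gamma\backslash G$. So equidistribution gives $|\int_N\langle p_1^*\alpha_\theta,p_2^*\alpha_\theta\rangle|\le\delta\int_M|\alpha_\theta|^2$.

Let $e_i(\cu)$ be the degree of $p_i$ on a cusp $\cu$ of $N$, divided by the total degree. Let $\capa_i(\cu)$ be the cusp term for $p_i^*\omega_\theta$, so that $\capa_i(\cu)\le e_i(\cu)Q(\theta)$. The cusp term for $\Omega_\theta$ is at least
$$\capa_1(\cu)+\capa_2(\cu)-2\sqrt{e_1(\cu)e_2(\cu)}\;Q(\theta).$$
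Far out in $\cu$ we have $(y_2/y_1)^d\asymp e_2/e_1$, and $\cu$ contains a proportion $\asymp e_1$ of the rays in Lemma \ref{rays}. So the cusps with $e_2>C\delta e_1$ have $\sum e_1\le C\delta$. Since $\sum_\cu e_i=1$, Cauchy--Schwarz gives $\sum_\cu\sqrt{e_1e_2}\le C\sqrt\delta$. Taking $\delta$ small proves Proposition \ref{small}.

\bigskip\noindent
{\bf Proof of Proposition \ref{noncong}:}
The idea of playing Hecke operators against the congruence subgroup property of a larger group is familiar from noncongruence modular forms, where it is due to Serre (see \cite{Be}). We use the following case of a theorem of Prasad and Rapinchuk \cite{PrR}. Their hypothesis, the Margulis--Platonov conjecture, is known for quaternion algebras \cite[Chapter 9]{PlR}.

\medskip\noindent
{\bf Congruence Subgroup Theorem:} {\em Let $S$ be a set of primes of $K$, unramified in $B$, which contains all but finitely many of the primes that split completely in some finite Galois extension of $K$. Let $\Delta$ be the group of elements of $B^1$ which lie in $\OO_\p$ for all $\p\notin S$. Then every finite index subgroup of $\Delta$ is a congruence subgroup.}

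\medskip
Up to finitely many primes, ${\mathcal S}$ is the set of primes that split completely in the narrow Hilbert class field. Discard the finitely many $\p$ for which the closure of $\ker\rho$ does not contain $\OO_\p^1$. For distinct remaining $\p$ and $\q$, choose $a\in D_\p$ and $b\in D_\q$, and put $h=a^{-1}b$ and $I=\Gamma_0\cap h\Gamma_0h^{-1}$. Both $I$ and $h^{-1}Ih$ contain the principal congruence subgroup of level $\p\q$. So $\rho(\gamma)$ and $\rho(h^{-1}\gamma h)$ are irreducible representations of $I$, each with image $\rho(\Gamma_0)$.

If these representations are inequivalent, then (\ref{mackey}), with $\Gamma_0$ in place of $\Gamma$, and Lemma \ref{count} show that $\E(T_\p\tr\rho\;\overline{T_\q\tr\rho})\to0$. Let $S$ be the set of $\p$ for which they are equivalent for some $\q$. If ${\mathcal S}\setminus S$ is infinite, Lemma \ref{key} finishes the proof. We assume that it is finite and show that $\ker\rho$ is congruence.

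Given $\p\in S$, with $\q$ and $h$ as above, let $\Delta_\p$ be the group of elements of $B^1$ which lie in $\OO\cap h\OO h^{-1}$ locally at every prime other than $\p$. It is dense in $\SL_2(K_\p)$. Its action on the tree shows that it is the amalgam of $\Delta_\p\cap\Gamma_0$ and $\Delta_\p\cap h\Gamma_0h^{-1}$ over $I$. So the equivalence extends $\rho$ from $\Delta_\p\cap\Gamma_0$ to a homomorphism $\rho_\p:\Delta_\p\to\rho(\Gamma_0)$.

To combine these extensions, complete $B^1$ in the topology defined by the finite index subgroups of $\Gamma_0$. The completion maps onto the finite adelic group $\widehat B^1$, with kernel ${\mathcal C}$. The preimage of $\widehat\OO^1$ is the profinite completion $\widehat\Gamma_0$. Let $J_\p$ be the preimage of $\SL_2(K_\p)$; it is normal and lies in the closure of $\Delta_\p$. By continuity, $\rho$ is defined on $\widehat\Gamma_0$ and $\rho_\p$ on $J_\p$, and they agree on the intersection. Put
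$${\mathcal C}'={\mathcal C}\cap\ker\rho,\qquad H_\p=J_\p\cap\ker\rho_\p .$$

The group $\widehat\Delta$ generated by $\widehat\Gamma_0$ and the $J_\p$, $\p\in S$, contains $\Delta$ and normalizes ${\mathcal C}'$. Since $\SL_2(K_\p)$ has no proper subgroup of finite index, $H_\p/{\mathcal C}'$ maps isomorphically onto it. It is therefore the smallest finite index subgroup of $J_\p/{\mathcal C}'$, and so $H_\p$ is normal in $\widehat\Delta$. If $H$ is the group generated by the $H_\p$, then $\widehat\Delta=H\widehat\Gamma_0$.

An element of $H$ is a product of elements $h_\p\in H_\p$ over finitely many distinct primes. If it lies in $\widehat\Gamma_0$, then its image in $\widehat B^1$ shows that each $h_\p$ does too. In that case $\rho(h_\p)=\rho_\p(h_\p)=1$. Thus $\rho$ is trivial on $H\cap\widehat\Gamma_0$, and it extends to $\widehat\Delta$ with the same finite image. By the Congruence Subgroup Theorem its kernel in $\Delta$, and hence in $\Gamma_0$, is congruence. This proves Proposition \ref{noncong}.

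\bigskip\noindent
{\bf Proof of Proposition \ref{class}:}
The set $\TT(X)$ consists of the lattice points in a region which becomes round after multiplication by a unit. It is therefore equidistributed in residue classes, and in intervals at the other archimedean places, with error $O(X^{d-c})$ for moduli of norm at most $X^c$.

Let $\m$ be divisible by $2$, by the primes ramified in $B$, and by the level of $\Gamma_1$. An integer $t$ is admissible exactly when it is the trace of an element $\widehat\gamma$ of the closure of $\Gamma_1$ in $\widehat\OO^1$. At $\p\nmid\m$ we may always take $\widehat\gamma_\p$ to be the companion matrix, and we do so. The condition is then that $t$ lie in a certain compact subset of $\prod_{\p|\m}O_{K,\p}$. The trace is a submersion at noncentral elements, so this subset has nonempty interior and null boundary. This proves the first assertion.

Let $\ell(t)$ be the total length of the quotient by $\Gamma_1$ of the disjoint union of the axes of its elements of trace $t$. If $\epsilon X\le|t|\le X$, these elements have translation length between $R-C_\epsilon$ and $R-1$. Integrating $k_R$ over tubes around their axes gives $\E_{\Gamma_1}(\one_{\tr=t})\ge c_\epsilon X^{-2d}\ell(t)$. So we must show that $\ell(t)\ge\delta X^d$ for most admissible $t$.

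Let $F=K(\sqrt{t^2-4})$, and let $\chi_t$ be its quadratic character. The units of $F$ of relative norm one form a group of rank one, so each $F$ arises from $O(\log X)$ elements of $\TT(X)$. As $t$ is admissible, $F$ embeds in $B$ everywhere locally, and hence globally. Write $F=K(\gamma)$ with $\gamma\in B^1$ of trace $t$, and choose $g\in\widehat B^\times$ with $g^{-1}\gamma g=\widehat\gamma$. Let $U\subset\widehat\OO^\times$ be the principal congruence subgroup of level $\m$, and let $V=\widehat F^\times\cap gUg^{-1}$.

Write $K_+^\times$ for the totally positive elements. Suppose that $x\in\widehat F^\times$ satisfies $\nrd(xg)\in K_+^\times\nrd(U)$. By strong approximation $xg=bu$, with $b\in B^\times$ and $u\in U$. Then $b^{-1}\gamma b=u\widehat\gamma u^{-1}$ is an element of $\Gamma_1$ with trace $t$. Its conjugacy class under $B^\times\cap U$ determines the class of $x$ in $F^\times\backslash\widehat F^\times/V$, and its centralizer in that group is conjugate to $F^\times\cap V$. By class field theory, the allowed $x$ form a coset of a subgroup of bounded index, unless $F$ is one of finitely many fields. We discard those fields. The number of conjugacy classes obtained is then at least
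$$c\,h_F\,[\widehat O_F^\times:V]\big/[O_F^\times:F^\times\cap V].$$

The units of $F$ with translation length zero contain $O_K^\times\cap U$ with bounded index. So each class contributes length at least $c\,{\rm Reg}_F\,[O_F^\times:F^\times\cap V]$. As groups of isometries, $B^\times\cap U$ and $\Gamma_1$ are commensurable. Hence $\ell(t)\ge c\,h_F{\rm Reg}_F\,[\widehat O_F^\times:V]$. For $\p\nmid\m$, the group $V_\p$ is the unit group of $O_{K,\p}[\gamma]$. The class number formula now gives
$$\ell(t)\ge c\,|{\mathfrak d}|^{1/2}\,L(1,\chi_t)\prod_{\p|{\mathfrak d}}(1-|\p|^{-1}),$$
where ${\mathfrak d}$ is the part of $(t^2-4)$ prime to $\m$.

By equidistribution, $|{\mathfrak d}|\ge\delta X^{2d}$ for all but a small proportion of $t$. The sum $\sum_{\p|{\mathfrak d}}|\p|^{-1}$ has bounded mean: use equidistribution for $|\p|\le(\log X)^2$, and note that there are only $O(\log X)$ other divisors.

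As in \cite{KZ}, it remains to bound $L(1,\chi_t)$ from below for most $t$. The primitive ray class characters of $K$ with conductor of norm at most $Y$ have, in all, $O(Y^{C(1-\sigma)})$ zeros with real part at least $\sigma$ and height at most $Y$ (see \cite{W,HT}). Fix $\sigma<1$ close to $1$. Then, for all but $o(X^d)$ values of $t$, the function $L(s,\chi_t)$ has no zero with real part at least $\sigma$ and height at most $X$. For these $t$, the usual contour shift (as in \cite[Section 2]{GS}) gives
$$\log L(1,\chi_t)=\sum_{|\p|\le(\log X)^C}\frac{\chi_t(\p)}{|\p|}+O(1).$$
For $\p\nmid\m{\mathfrak d}$, the value $\chi_t(\p)$ is the quadratic residue symbol of $t^2-4$. This symbol has mean $-1/|\p|$ as $t$ varies modulo $\p$. By equidistribution modulo $\p\q$, the sum formed with these symbols has bounded mean square. So $L(1,\chi_t)\ge\delta$ for all but a small proportion of $t$. This proves Proposition \ref{class}, and the proof of Theorem \ref{main} is complete.

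\bigskip
We next deduce Corollary \ref{fibers}. Apply tameness \cite{Ag1,CG} and the sharper Covering Theorem of \cite{CL} to the cover $\HH^3/\Lambda\to\HH^3/\Gamma_0$. They show that $\Lambda$ is a fiber subgroup or a singular fiber subgroup of a finite index subgroup $\Gamma'$ of $\Gamma_0$. In the first case Theorem \ref{main} applies directly.

In the second case, $\Gamma'$ maps onto the infinite dihedral group with some kernel $\Lambda'$, and $\Lambda=\Lambda'\cup a\Lambda'$, where $a$ maps to a reflection. Theorem \ref{main} applies to $\Lambda'$. Choose an even $m$ such that the preimage $\Gamma_m$ of the translations by $m\Z$ lies in $\overline{\Lambda'}$. Theorem \ref{main} also applies to the lattice $\Gamma_m\cup a\Gamma_m$, which contains $\Lambda$. So almost every $t$ admissible for $\Lambda$ is the trace of an element of $\Gamma_m$ or of $a\Gamma_m$. Almost every trace of $\Gamma_m$ is a trace of $\Lambda'$, and every element of $a\Gamma_m$ is conjugate in $\Gamma'$ into $a\Lambda'$. This gives the statement about traces, the count of admissible integers coming from Proposition \ref{class}.

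To pass to lengths, it is enough to show that the map from traces to lengths is at most four-to-one outside a subset of $\TT(X)$ of size $o(X^2)$. The length $\ell$ satisfies $4\cosh\ell=|t|^2+|t^2-4|$. Let $K'$ be the compositum of $K$ and its complex conjugate. For those $t$ with $|t^2-4|\notin K'$, the length determines $|t|^2$ and $|t^2-4|$, and hence determines $t$ up to sign and conjugation. For the others, $(t^2-4)(\bar t^2-4)$ is a square in $K'$. Modulo a prime of $K'$ over a completely split rational prime $p$, the pair $(t,\bar t)$ is equidistributed. So this product is a square modulo that prime with probability $1/2+O(1/p)$, independently for distinct $p$. These $t$ therefore have density zero, and Corollary \ref{fibers} follows.

For Corollary \ref{many}, take $d=2$ and $\Gamma_0$ cocompact. By \cite{Ag2}, a torsion-free congruence subgroup of $\Gamma_0$ has a finite index subgroup $\Gamma$ which fibers and has first Betti number at least two. So $\Gamma$ has infinitely many fiber subgroups $\Lambda_j$. Their congruence closures contain the lattice $\overline{[\Gamma,\Gamma]}$, so infinitely many of these closures coincide. The assertion about lengths now follows from Theorem \ref{main} and the preceding paragraph.

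The commensurator of $\Lambda_j$ is a lattice \cite{LLR} containing $\Gamma$. There are only finitely many such lattices, and each has finite index in its normalizer. If infinitely many $\Lambda_j$ were commensurable up to conjugacy, two of them would therefore be commensurable as subgroups. This is impossible for distinct fiber subgroups of $\Gamma$, and Corollary \ref{many} follows.

\bigskip
Finally, the estimate (\ref{llt}) says more than that the traces occur. It shows that the local limit law for the homology classes of all closed geodesics already holds among the geodesics with a single typical trace. When $M$ is compact, $w_R$ is a Gaussian density with covariance proportional to $R$.

\medskip\noindent
{\bf Local Limit Theorem:} {\em Let $\Gamma$ have finite index in $\Gamma_0$, let $\phi:\Gamma\to\Z^r$ be a surjection, and let $\mu_R(t,v)=\E_\Gamma(\one_{\tr=t,\ \phi=v})$ be the weighted number of closed geodesics with trace $t$ and homology class $v$. There is an integer $m\ge1$ such that, as $R\to\infty$ and uniformly in $v\in\Z^r$,
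$$\sum_t\Bigl|\,\mu_R(t,v)-m^r\,w_R(v)\sum_{v'\equiv v\ ({\rm mod}\ m)}\mu_R(t,v')\Bigr|=o(w_R(0)).$$}

\end{document}
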